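\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\YM}{\mathcal{YM}}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Yang-Mills minimizers outside two explicit intervals of charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the Yang-Mills energy on a fixed bundle over a closed oriented four-manifold, for any metric and any compact simple structure group. Minimizers exist up to the first charge that carries an instanton. We prove that they exist again at every charge which exceeds that one by at least $h/2$, where $h$ is the dimension of the obstruction space of the instanton. So no charge is missed if $h\le 2$, and this is false for $h=3$. We also show that arbitrarily many charges can be missed for $SO(3)$-bundles with $w_2\ne0$ over simply connected manifolds.
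\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected oriented Riemannian $4$-manifold and let $G$ be a compact connected Lie group with simple Lie algebra $\g$. A long root gives an embedding $\rho:\im\HH=\mathfrak{su}(2)\to\g$, and we normalize the invariant inner product by $\abs{\rho(\mathbf i)}^2=2$. The energy of a connection $A$ on a principal $G$-bundle $P$, and the charge of $P$, are
\begin{equation}\label{eqn:CW}
\YM(A)=\norm{F_A^+}_2^2+\norm{F_A^-}_2^2,\qquad
k=\frac1{8\pi^2}\left(\norm{F_A^-}_2^2-\norm{F_A^+}_2^2\right).
\end{equation}
The bundle is determined by $k$ and a class $\eta\in H^2(M,\pi_1(G))$. For fixed $\eta$, the possible charges form a coset $K_\eta$ of $\Z$ in $\mathbb Q$ (see \cite{AHS,Sed}). We write $P_{\eta,k}$ for the bundle and $\mathcal C_{\eta,k}$ for its space of smooth connections. For $G=SO(3)$ we have $\eta=w_2$ and $k=-p_1/4$.

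We call $k\in K_\eta$ a \emph{gap} if $\YM$ does not attain its infimum on $\mathcal C_{\eta,k}$. By \eqref{eqn:CW}, a charge that carries an anti-selfdual (ASD) or selfdual (SD) connection is not a gap. Set
\begin{align*}
k_+&=\inf\{k\in K_\eta: P_{\eta,k}\text{ has an ASD connection}\}\ge0,\\
k_-&=\sup\{k\in K_\eta: P_{\eta,k}\text{ has an SD connection}\}\le0 .
\end{align*}

Sedlacek \cite{Sed} found a minimizer when $\eta$ is fixed and $k$ is free. For fixed $k$, the main theorem of Yin \cite{Yin} can be stated as follows.

\begin{thm}[Yin]\label{thm:yin}
For $G=SO(3)$ there is no gap in $[k_-,k_+]$. In particular, every $SO(3)$-bundle with $\abs{p_1}\le3$ has a minimizer.
\end{thm}

This gives no minimizer beyond the first instanton. At the other end, Taubes \cite{T89} showed that instantons exist once $\abs k$ exceeds a threshold depending on the metric. Thus $k_\pm$ are finite and there are finitely many gaps. Our aim is to locate them.

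The obstruction space of an ASD connection $A$ is
\[
H^2_A=\operatorname{coker}d_A^+=\{\omega\in\Omega^+(\g_P): d_A\omega=0\}.
\]
Let $h_+$ be the least value of $\dim H^2_A$ among the ASD connections on $P_{\eta,k_+}$, and define $h_-$ by reversing the orientation. Let $s$ be the scalar curvature, $w_\pm$ the largest eigenvalue of the Weyl curvature $W^\pm$, and $\Delta\ge0$ the Laplacian on functions. Put
\[
\tau_\pm(g)=\inf_{t>0}\operatorname{Tr}e^{-t(\Delta+s/3-2w_\pm)} .
\]

\begin{thm}\label{thm:main}
For every $(M,g)$, $G$ and $\eta$ as above and every $k\in K_\eta$, the following hold.

(1) If $k_-\le k\le k_+$, then every minimizing sequence in $\mathcal C_{\eta,k}$ has a subsequence converging, without loss of energy, to a smooth minimizer in $\mathcal C_{\eta,k}$. For any other $k$, the infimum is $8\pi^2\abs k$ and some minimizing sequence bubbles.

(2) If $k\ge k_++h_+/2$ or $k\le k_--h_-/2$, then $\mathcal C_{\eta,k}$ contains a minimizer.

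(3) $h_\pm\le 3\dim G\cdot\tau_\pm(g)$.

Hence all gaps lie in $(k_--h_-/2,\,k_-)\cup(k_+,\,k_++h_+/2)$. There are at most $\frac32\dim G\,(\tau_++\tau_-)$ of them, and none if $h_+,h_-\le2$.
\end{thm}

\begin{rem}
If $\eta$ is the class of a flat connection $\Theta$, then $k_\pm=0$ and $h_++h_-\le\dim H^2(M;\operatorname{ad}\Theta)$, so the bound is independent of the metric. Also, a compact connected group is a finite cover of a product of a torus and simple groups, and $\YM$ splits accordingly. The theorem therefore applies to such a group one simple factor at a time.
\end{rem}

For $\eta=0$, gaps are known to arise from bubbling off the trivial connection. One might hope that there are none when no flat connection is available. This is false.

\begin{thm}\label{thm:gaps}
Let $G=SO(3)$ and let $M$ be simply connected with $b^+>0$. Let $c\in H^2(M,\Z)$ be primitive with $c^2<0$, and let $\eta\neq0$ be its reduction mod $2$. There is a smooth metric with the following property. For $k\in K_\eta$ with $-c^2\le 4k\le b^++1$, the class $\mathcal C_{\eta,k}$ contains a minimizer if and only if $4k=-n^2c^2$ for an odd integer $n$.
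\end{thm}

For example, on $N\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ there are a metric and a class $w_2$ such that a bundle with $0<-p_1\le N+1$ has a minimizer exactly when $-p_1$ is a perfect square. Theorem \ref{thm:gaps} also shows how far the range $\abs{p_1}\le3$ can be enlarged.

\begin{cor}\label{cor:range}
Let $M$ be simply connected with $b^+,b^-\ge2$. Let $P$ be an $SO(3)$-bundle with $\abs{p_1}\le\min(b^+,b^-)+1$, such that $w_2(P)$ is zero or differs from $w_2(M)$. Then $P$ has a minimizer for every metric if and only if either $\abs{p_1}\le3$, or $\abs{p_1}=4$ and $w_2(P)\ne0$.
\end{cor}

\begin{rem}\label{rem:sharp}
The length of the intervals in Theorem \ref{thm:main} has the right order. Take $G=SU(2)$ and $M$ simply connected with $b^+>0$, so that $k_+=0$ and $h_+=3b^+$. For a generic metric there is no ASD connection with $0<8k<3b^++3$ (see \cite[Section 4.3]{DK}). So every $k$ with $0<k\le h_+/8$ is a gap. The condition $h_\pm\le2$ is optimal: for the Fubini-Study metric on $\mathbb{CP}^2$ we have $h_+=3$, and there is no ASD connection of charge one (see \cite[Section 4.1]{DK}).

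We do not determine the best constant between $1/8$ and $1/2$. Nor do we know whether, for general $\eta$, the number of gaps is bounded in terms of $M$ and $G$ alone.
\end{rem}

Part (1) of Theorem \ref{thm:main} follows the scheme of \cite{Yin}. It rests on a strict energy inequality which goes back to Taubes \cite{T84a}; see also \cite{IM,MR}. The main new point is part (2), which comes from the next theorem.

\begin{thm}\label{thm:tech}
Let $A$ be any ASD connection on $P_{\eta,k}$. For every integer $j\ge\frac12\dim H^2_A$, the bundle $P_{\eta,k+j}$ has a smooth ASD connection.
\end{thm}

For the trivial $SU(2)$-connection this kind of statement is due to Taubes \cite{T82,T84b}, whose bound $4b^+/3$ is smaller than our $3b^+/2$ when $b^+$ is large. Theorem \ref{thm:tech} assumes nothing about $A$, $G$ or $g$.

Its proof begins with the reduction to finite dimensions developed in \cite{T84b,Don} and \cite[Chapter 7]{DK}. We do this in detail, since we need the leading term for an arbitrary $A$. That term is a system of $\dim H^2_A$ quadratic equations in the gluing parameters, and its zeros need not be transverse. We show by a homological argument that some zero survives every small perturbation. The factor $1/2$ comes from one fact: the subset of $\mathbb{RP}^3$ on which a nonzero traceless quadratic form is nonpositive has no rational cohomology in degrees $2$ and $3$. The idea of studying a quadratic map through such sets comes from Agrachev's theory; see \cite{AL}.

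Section \ref{sec:pre} contains preliminaries. The test connections are built in Section \ref{sec:test}, and the finite dimensional problem is solved in Section \ref{sec:zero}. Theorems \ref{thm:tech} and \ref{thm:main} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:gaps} and its corollary in Section \ref{sec:gaps}.

\section{Preliminaries}\label{sec:pre}

\subsection{Limits of minimizing sequences}
Let $m_\pm(k)$ be the infimum of $\norm{F^\pm_A}_2^2$ over $\mathcal C_{\eta,k}$. By \eqref{eqn:CW}, a minimizing sequence for $\YM$ minimizes both of these quantities. We use the following result of \cite{Sed}.

\begin{thm}[Sedlacek]\label{thm:sed}
Let $A_i$ be a minimizing sequence in $\mathcal C_{\eta,k}$. There are a subsequence, a charge $l\in K_\eta$ and a smooth Yang-Mills connection $A_\infty\in\mathcal C_{\eta,l}$ with the following property. The complement of a finite set is covered by balls on which, in suitable gauges, $A_i\to A_\infty$ weakly in $W^{1,2}$ and $F_{A_i}\to F_{A_\infty}$ weakly in $L^2$.
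\end{thm}

This is the convergence meant in Theorem \ref{thm:main}. Weak lower semicontinuity gives
\begin{equation}\label{eqn:lsc}
\norm{F^\pm_{A_\infty}}_2^2\le m_\pm(k).
\end{equation}

\subsection{Standard bubble}
For $y\in\R^4=\HH$ put $r=\abs y$ and $\psi=\im(y\,d\bar y)$. The three components of $d\psi=dy\wedge d\bar y$ are constant and form an orthogonal basis of $\Lambda^+$. The gauge transformation $y/r$ takes the ASD connection $\im(\bar y\,dy)/(\lambda^2+r^2)$, of charge one, to $\lambda^2\psi/(r^2(\lambda^2+r^2))$. So for $\lambda>0$ and $q\in\HH\setminus\{0\}$,
\begin{equation}\label{eqn:I}
I_{\lambda,q}=\frac{\lambda^2\,\rho(q\psi\bar q)}{r^2(\lambda^2\abs q^2+r^2)}
\end{equation}
is an ASD $G$-connection of charge one and scale $\lambda\abs q$, with a removable singularity at $0$. It depends only on $\pm q$.

A \emph{site} $p$ consists of a point $x\in M$, an oriented orthonormal frame of $T_xM$ and a point of $P_x$. It identifies $T_xM$ with $\HH$ and $(\g_P)_x$ with $\g$. To $\omega\in(\Lambda^+\otimes\g_P)_x$ we attach the quadratic form on $\HH$
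\[
Q_p(\omega)(q)=\langle\omega,\rho(q\,d\psi\,\bar q)\rangle .
\]
For a section $\omega$, we write $Q_p(\omega)$ for $Q_p(\omega(x))$. Since $\sum_{q\in\{1,\mathbf i,\mathbf j,\mathbf k\}}qv\bar q=0$ for $v\in\im\HH$, this form is traceless. If it is nonzero, it takes both signs.

\begin{lem}\label{lem:alg}
Fix $x$ and the frame, and let $U\subset(\Lambda^+\otimes\g_P)_x$ be a subspace of dimension $1$ or $2$. Then $Q_p$ is injective on $U$ for an open dense set of points of $P_x$.
\end{lem}

\begin{proof}
Let $\pi$ be the orthogonal projection of $\g$ onto $\mathfrak s=\rho(\im\HH)$. Rotations span all $3\times3$ matrices, so $Q_p(\omega)=0$ if and only if $\pi\omega=0$. Identify $P_x$ with $G$ and put $f_\omega(u)=\pi(\operatorname{Ad}_u\omega)$. This function is real analytic on the connected group $G$, so it suffices to find one $u$ for which $\omega\mapsto f_\omega(u)$ is injective on $U$. The conjugates of $\mathfrak s$ span a nonzero ideal, which is $\g$. Hence $f_\omega\not\equiv0$ for $\omega\ne0$. This settles dimension $1$.

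Let $\omega_1,\omega_2$ be a basis of $U$ and suppose no such $u$ exists. Then $f_{\omega_2}=cf_{\omega_1}$ on the open set where $f_{\omega_1}\ne0$, for a smooth function $c$. Fix $u$ in this set and put $\zeta=\operatorname{Ad}_u(\omega_2-c(u)\omega_1)$. Differentiating along $\exp(tX)u$ gives
\[
\pi[X,\zeta]=dc(X)\,f_{\omega_1}(u),\qquad X\in\g .
\]
So for each of the three components $\zeta_a\in\g$ of $\zeta$, the map $X\mapsto\pi[X,\zeta_a]$ has rank at most one. Its adjoint is $v\mapsto[\zeta_a,v]$ on $\mathfrak s$. The kernel of the adjoint is then a subalgebra of $\mathfrak{su}(2)$ of dimension at least two, so it is all of $\mathfrak s$. Thus $dc=0$. It follows that $f_{\omega_2-c\omega_1}$ vanishes on an open set for some constant $c$, and hence vanishes identically. This is a contradiction.
\end{proof}

\subsection{The obstruction space}
Let $A$ be ASD. Since $F_A^+=0$, the Weitzenb\"ock formula (see \cite{FU}) for $\omega\in H^2_A$ reads
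\begin{equation}\label{eqn:weitz}
\nabla_A^*\nabla_A\omega+\frac s3\omega-2W^+\omega=0.
\end{equation}
By Aronszajn's unique continuation theorem, a nonzero $\omega$ cannot vanish on an open set.

\begin{lem}\label{lem:ucp}
If $U\subset H^2_A$ has dimension $1$ or $2$, then evaluation at $x$ is injective on $U$ for an open dense set of points $x\in M$.
\end{lem}

\begin{proof}
Openness is clear, and the case of dimension $1$ is unique continuation. Suppose a basis $\omega_1,\omega_2$ is pointwise dependent on an open set. Then $\omega_2=f\omega_1$ on a ball where $\omega_1$ has no zero, and $df\wedge\omega_1=0$ there. The wedge product with a nonzero one-form is injective on $\Lambda^+$, so $f$ is constant. This contradicts unique continuation.
\end{proof}

The next bound is an instance of heat kernel domination \cite{HSU}.

\begin{lem}\label{lem:heat}
$\dim H^2_A\le3\dim G\cdot\tau_+(g)$.
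\end{lem}

\begin{proof}
Let $L=\Delta+s/3-2w_+$. By \eqref{eqn:weitz} and Kato's inequality, $L\abs\omega\le0$ weakly. The heat kernel of $L$ is positive, so $\abs\omega\le e^{-tL/2}\abs\omega$. The Cauchy-Schwarz inequality gives $\abs{\omega(x)}^2\le e^{-tL}(x,x)\norm\omega_2^2$. Evaluation at $x$ has rank at most $3\dim G$. Hence an orthonormal basis of $H^2_A$ satisfies $\sum_\alpha\abs{\omega_\alpha(x)}^2\le3\dim G\cdot e^{-tL}(x,x)$. Now integrate over $M$.
\end{proof}

\section{Construction of test connections}\label{sec:test}

\subsection{Gluing}
Let $A\in\mathcal C_{\eta,k}$ and write $P=P_{\eta,k}$. Take sites $p_1,\dots,p_j$ over distinct points $x_1,\dots,x_j$. They determine normal coordinates $y$ and radial gauges on small disjoint balls $B_{2\delta}(x_i)$. In these gauges $\abs A\le Cr$. The space of gluing parameters is
\[
\mathcal Q=\big((\HH\setminus\{0\})/\pm1\big)^j .
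\]
Fix a compact set $\mathcal K\subset\mathcal Q$. In this section $q\in\mathcal K$, $\lambda$ is small, and all constants are independent of $q$ and $\lambda$.

Let $\varphi$ be a smooth cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On the punctured ball about $x_i$ set
\[
A'=\hat A+\varphi(r/\delta)I_i,\qquad \hat A=(1-\varphi(r/\lambda))A,\qquad I_i=I_{\lambda,q_i},
\]
and put $A'=A$ outside the balls. Since $A'=I_i$ for $r\le\lambda$, it extends to a smooth connection on a bundle $P'\cong P_{\eta,k+j}$. Away from the $x_i$ we identify $P'$ with $P$. In particular the two bundles have the same $L^p$ spaces of forms.

Put $b=A'-A$ and $R=F^+_{A'}-F^+_A$. Both are supported in the balls.

\subsection{Energy estimate}

\begin{lem}\label{lem:exp}
We have $\norm R_2+\norm b_{4/3}\le C\lambda^2\abs{\log\lambda}$. If $\omega\in\Omega^+(\g_P)$ satisfies $d_A\omega=0$, then, uniformly on $\mathcal K$,
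\begin{equation}\label{eqn:exp}
\lim_{\lambda\to0}\lambda^{-2}\int_M\langle R,\omega\rangle\,dV=-\frac{\pi^2}2\sum_{i=1}^jQ_{p_i}(\omega)(q_i).
\end{equation}
\end{lem}

\begin{proof}
We first show that on each ball
\begin{equation}\label{eqn:pt}
\abs b\le\frac{C\lambda^2}{r(\lambda^2+r^2)},\qquad\abs R\le\frac{C\lambda^2}{\lambda^2+r^2}.
\end{equation}
The first bound follows from \eqref{eqn:I}, and so does the second for $r\ge\delta$. For $r\le\delta$,
\[
R=(F_{\hat A}-F_A)^++F_{I_i}^++[\hat A\wedge I_i]^+ .
\]
The first term is bounded and supported in $r\le2\lambda$. The form $F_{I_i}$ is ASD for the Euclidean metric, which differs from $g$ by $O(r^2)$. So the second term is at most $Cr^2\lambda^2/(\lambda^2+r^2)^2$. The third is at most $Cr\abs{I_i}$. This proves \eqref{eqn:pt}, and integration gives the bounds on the norms.

Let $b_0=\varphi(r/\delta)r^{-4}\rho(q_i\psi\bar q_i)$ on the $i$-th ball, extended by zero. Then $\lambda^{-2}b\to b_0$ in $C^1$ on compact sets avoiding the $x_i$, so $\lambda^{-2}R\to d_A^+b_0$ there. The convergence is uniform in $q$, and $\lambda^{-2}\abs R\le Cr^{-2}$ is integrable. So the limit in \eqref{eqn:exp} is uniform and equals $\int\langle d_Ab_0\wedge\omega\rangle$. Since $d_A\omega=0$, Stokes' theorem turns this into
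\[
-\sum_i\lim_{\epsilon\to0}\epsilon^{-4}\int_{\partial B_\epsilon(x_i)}\langle\rho(q_i\psi\bar q_i)\wedge\omega\rangle .
\]
Here we may replace $\omega$ by the constant form $\omega(x_i)$, with an error $O(\epsilon)$. Applying Stokes' theorem on the Euclidean ball, whose volume is $\pi^2\epsilon^4/2$, we obtain \eqref{eqn:exp}.
\end{proof}

\begin{cor}\label{cor:strict}
Let $A\in\mathcal C_{\eta,k}$ be Yang-Mills and let $j\ge1$. Then $m_+(k+j)\le\norm{F_A^+}_2^2$, and the inequality is strict unless $A$ is ASD.
\end{cor}

\begin{proof}
The Yang-Mills equation and the Bianchi identity give $d_AF_A^+=0$. By Lemma \ref{lem:exp},
\[
\norm{F^+_{A'}}_2^2=\norm{F^+_A}_2^2-\pi^2\lambda^2\sum_iQ_{p_i}(F^+_A)(q_i)+o(\lambda^2).
\]
This gives the inequality. If $F^+_A\not\equiv0$, take the $x_i$ where it is nonzero. Lemma \ref{lem:alg} gives sites with $Q_{p_i}(F_A^+)\ne0$. These forms are traceless, so we can choose each $q_i$ to make the corresponding term positive.
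\end{proof}

\subsection{Reduction to finite dimensions}
Now let $A$ be ASD, and give $V=H^2_A$ the $L^2$ inner product. Define $\Phi:\mathcal Q\to V$ by
\begin{equation}\label{eqn:Phi}
\langle\Phi(q),\omega\rangle=\sum_{i=1}^jQ_{p_i}(\omega)(q_i),\qquad\omega\in V.
\end{equation}

\begin{prop}\label{prop:red}
For small $\lambda$ there are continuous maps $\Psi_\lambda:\mathcal K\to V$, converging uniformly to $\Phi$ as $\lambda\to0$, with the following property. If $\Psi_\lambda$ has a zero, then $P_{\eta,k+j}$ has a smooth ASD connection.
\end{prop}

\begin{proof}
\emph{Step 1: an approximate inverse.}
Let $\Pi$ be the $L^2$ projection onto $V$. Let $T_0$ be $(d_A^+)^*$ composed with the Green operator of $d_A^+(d_A^+)^*$. Then $d_A^+T_0=1-\Pi$ and $\norm{T_0\xi}_4\le C\norm\xi_2$.

Regard $I_i$ as a connection on the round $S^4$, by stereographic projection at scale $\lambda\abs{q_i}$. Its obstruction space vanishes by \eqref{eqn:weitz}. So the same formula defines a right inverse $T_i$ of the Euclidean operator $d^+_{I_i}$. All the $T_i$ are conjugates of one operator by dilations and constant gauge transformations. By the conformal invariance of the norms,
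\[
\norm{T_i\xi}_{L^4(\R^4)}+\norm{d_{I_i}T_i\xi}_{L^2(\R^4)}\le C\norm\xi_{L^2(\R^4)} .
\]
For the same reason $T_i$ and $d_{I_i}T_i$ are strongly continuous in $q_i$. They depend only on $\pm q_i$.

Let $\gamma_i=\varphi(r/\lambda^{1/2})$ on the $i$-th ball, extended by zero, and let $\gamma_0=1-\sum_{i\ge1}\gamma_i$. Choose smooth functions $\beta_i:M\to[0,1]$ as follows. For $i\ge1$, $\beta_i$ is $1$ on $B_{2\lambda^{1/2}}(x_i)$ and $0$ outside $B_{\lambda^{1/4}}(x_i)$. The function $\beta_0$ is $0$ on the balls $B_{\lambda^{3/4}}(x_i)$ and $1$ outside the balls $B_{\lambda^{1/2}}(x_i)$. Interpolating in $\log r$, we arrange $\abs{d\beta_i}\le C/(r\abs{\log\lambda})$. Then, for all $i\ge0$,
\[
\beta_i\gamma_i=\gamma_i,\qquad\norm{d\beta_i}_4\le C\abs{\log\lambda}^{-3/4}.
\]

For $\xi\in L^2(\Lambda^+\otimes\g_P)$, let $\xi_i$ be the Euclidean SD part of $\gamma_i\xi$, and put
\[
T\xi=\beta_0T_0(\gamma_0\xi)+\sum_{i\ge1}\beta_iT_i\xi_i .
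\]
Then $\norm{T\xi}_4\le C\norm\xi_2$. Define $E$ by
\begin{equation}\label{eqn:E}
d^+_{A'}T\xi=\xi+E\xi-\beta_0\Pi(\gamma_0\xi).
\end{equation}
The terms of $E\xi$ come from three sources.
\begin{itemize}
\item The derivatives $d\beta_i$, whose $L^4$ norms were estimated above.
\item The difference $A'-A=b$ on the support of $\beta_0$, and the difference $A'-I_i=\hat A$ on the support of $\beta_i$. By \eqref{eqn:pt} and $|\hat A|\le Cr$, their $L^4$ norms there are $O(\lambda^{1/2})$.
\item The difference between the SD projections of $g$ and of the Euclidean metric, applied to $\gamma_i\xi$ and to $\beta_id_{I_i}T_i\xi_i$. This difference is $O(\lambda^{1/2})$ on the support of $\beta_i$.
\end{itemize}
H\"older's inequality gives $\norm{E\xi}_2\le C\abs{\log\lambda}^{-3/4}\norm\xi_2$. Both $T$ and $E$ are strongly continuous in $q$, and $R$ is continuous in $q$ with values in $L^2$.

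\emph{Step 2: the nonlinear equation.}
By Lemma \ref{lem:exp}, for small $\lambda$ the map
\[
\xi\mapsto-R-E\xi-\tfrac12[T\xi\wedge T\xi]^+
\]
preserves a ball of radius $C\lambda^2\abs{\log\lambda}$ in $L^2$, and has Lipschitz constant at most $1/2$ there. Its fixed point $\xi$ depends continuously on $q$. Put $a=T\xi$ and $v=\Pi(\gamma_0\xi)$. By \eqref{eqn:E},
\begin{equation}\label{eqn:sol}
F^+_{A'+a}=-\beta_0v,\qquad\norm a_4\le C\lambda^2\abs{\log\lambda}.
\end{equation}

\emph{Step 3: $a$ is smooth on $P'$.}
Fix $\lambda$ and $q$. On the bundles associated with $P'$, the operators $T$ and $E$ are classical pseudodifferential operators of orders $-1$ and $0$. Since $1+E$ is invertible on $L^2$, it is elliptic and its inverse has order $0$. So $T'=T(1+E)^{-1}$ has order $-1$, and
\begin{equation}\label{eqn:boot}
a=-T'\big(R+\tfrac12[a\wedge a]^+\big),
\end{equation}
where $R=F^+_{A'}$ is smooth. The operator $T'$ is bounded from $L^2$ to $L^4$ and from $L^3$ to $L^{12}$. Write $a=a_1+a_2$ with $a_1$ smooth. We may take $\norm{a_2}_4$ so small that $Lu=\frac12T'[a_2\wedge u]^+$ has norm less than $1$ on both $L^4$ and $L^{12}$. By \eqref{eqn:boot}, $(1+L)a\in L^{12}$, and hence $a\in L^{12}$. Then \eqref{eqn:boot} gives $a\in W^{1,6}$, and by induction $a\in W^{n,6}$ for all $n$.

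\emph{Step 4: the obstruction.}
Define
\[
\Psi_\lambda(q)=-\frac2{\pi^2\lambda^2}\Pi F^+_{A'+a}=\frac2{\pi^2\lambda^2}\Pi(\beta_0v).
\]
This map is continuous. If $\Psi_\lambda(q)=0$, pairing with $v$ gives $\int\beta_0\abs v^2=0$. Then $A'+a$ is ASD by \eqref{eqn:sol}.

For a unit vector $\omega\in V$,
\[
\int\langle F^+_{A'+a},\omega\rangle=\int\langle R,\omega\rangle+\int\langle d_{A'}a\wedge\omega\rangle+\frac12\int\langle[a\wedge a],\omega\rangle .
\]
Integrate the middle term by parts. The points $x_i$ contribute nothing, because $a$ and $\omega$ are bounded. Since $d_{A'}\omega=[b\wedge\omega]$, the last two terms are at most
\[
C\norm a_4\norm b_{4/3}+C\norm a_4^2\le C\lambda^4\abs{\log\lambda}^2 .
\]
Now \eqref{eqn:exp} shows that $\Psi_\lambda\to\Phi$ uniformly.
\end{proof}

\section{Zeros of the obstruction map}\label{sec:zero}

We keep $V=H^2_A$ and put $h=\dim V$. Given sites $p_1,\dots,p_j$ and a subset $J\subset\{1,\dots,j\}$, let
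\[
V_J=\{\omega\in V: Q_{p_i}(\omega)=0\text{ for all }i\in J\}.
\]

\begin{lem}\label{lem:gen}
For every $j$ there are sites over $j$ distinct points such that
\begin{equation}\label{eqn:gen}
\dim V_J\le\max(h-2\abs J,0)\qquad\text{for all }J.
\end{equation}
\end{lem}

\begin{proof}
Suppose $p_1,\dots,p_{i-1}$ have been chosen. In each nonzero $V_J$ with $J\subset\{1,\dots,i-1\}$, pick a subspace $U_J$ of dimension $\min(2,\dim V_J)$. By Lemma \ref{lem:ucp}, there is a new point $x_i$ at which evaluation is injective on every $U_J$. By Lemma \ref{lem:alg}, there is a site $p_i$ over $x_i$ such that $Q_{p_i}$ is injective on every $U_J$. Then $\dim V_{J\cup\{i\}}\le\max(\dim V_J-2,0)$.
\end{proof}

\begin{prop}\label{prop:zero}
Assume \eqref{eqn:gen} and $1\le h\le2j$. There are a compact set $\mathcal K\subset\mathcal Q$ and $\epsilon>0$ such that every continuous map $\Psi:\mathcal K\to V$ with $\abs{\Psi-\Phi}<\epsilon$ has a zero.
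\end{prop}

\begin{proof}
All homology and cohomology groups have rational coefficients. Let $S$ be the unit sphere of $V$, with fundamental class $[S]$. For $h=1$ this class is the difference of the two points. Let $N=(\mathbb{RP}^3)^j$. We identify $\mathcal Q$ with $N\times(0,\infty)^j$ by writing $q_i=\sqrt{t_i}\,u_i$ with $\abs{u_i}=1$. Consider the compact semialgebraic set
\[
Z=\{(\omega,u)\in S\times N: Q_{p_i}(\omega)(u_i)\le0\text{ for all }i\}.
\]

\emph{Step 1: $H^{3j}(Z)=0$.}
Let $Q$ be a nonzero traceless quadratic form on $\HH$. By shrinking the component in the positive eigenspaces, we see that $\{Q\le0\}\subset\mathbb{RP}^3$ deformation retracts onto the projectivization of the sum of the other eigenspaces. This is $\mathbb{RP}^0$, $\mathbb{RP}^1$ or $\mathbb{RP}^2$, so it has no rational cohomology above degree $1$.

Let $\pi:Z\to S$ be the projection, and let $n(\omega)$ be the number of indices $i$ with $Q_{p_i}(\omega)\ne0$. The fibre over $\omega$ is a product of $n(\omega)$ sets of the kind just described and $j-n(\omega)$ copies of $\mathbb{RP}^3$. It has no cohomology above degree $3j-2n(\omega)$. Since $\pi$ is proper, the stalks of $R^{3j-d}\pi_*\mathbb Q$ vanish outside the closed set
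\[
S_d=\{\omega\in S:2n(\omega)\le d\}=\bigcup_{2\abs J\ge2j-d}S\cap V_J .
\]
By \eqref{eqn:gen} and $h\le2j$, each $V_J$ in this union has dimension at most $d$. So $S_d$ is empty or a finite union of spheres of dimension less than $d$. Hence $H^d(S;R^{3j-d}\pi_*\mathbb Q)=0$ for every $d\ge0$. The Leray spectral sequence gives $H^{3j}(Z)=0$.

\emph{Step 2: a cycle on which $\langle\Phi,\omega\rangle>0$.}
The manifold $S\times N$ is closed and oriented, of dimension $h-1+3j$. Write $Z^c$ for the complement of $Z$. By Poincar\'e-Lefschetz duality,
\[
H_{h-1}(S\times N,Z^c)\cong H^{3j}(Z)=0 .
\]
So the class $[S]\times[\mathrm{pt}]$ is represented by a cycle in $Z^c$.

For $(\omega,u)\in Z^c$, the set of $t\in(0,\infty)^j$ with $\sum_it_iQ_{p_i}(\omega)(u_i)>0$ is nonempty and convex. A choice of $t$ that works at one point also works nearby. A partition of unity therefore gives a continuous choice of $t$ on $Z^c$. Use it to lift our cycle to a cycle $z$ in $S\times\mathcal Q$. By \eqref{eqn:Phi} and compactness, there is $\epsilon>0$ with $\langle\Phi(q),\omega\rangle\ge\epsilon$ on the support of $z$.

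The projection $S\times\mathcal Q\to S\times N$ is a homotopy equivalence. Hence $z$ is homologous to $S\times\{q^0\}$ for a point $q^0\in\mathcal Q$. Choose a compact set $\mathcal K$ such that $S\times\mathcal K$ contains both cycles and a homology between them.

\emph{Step 3: conclusion.}
Suppose $\abs{\Psi-\Phi}<\epsilon$ on $\mathcal K$ and $\Psi$ has no zero. Define $f:S\times\mathcal K\to S$ by $f(\omega,q)=\Psi(q)/\abs{\Psi(q)}$. On the support of $z$ we have $\langle f(\omega,q),\omega\rangle>0$. So $f$ is homotopic there to the projection onto $S$, and $f_*[z]=[S]\ne0$. But $f$ is constant on $S\times\{q^0\}$, which gives $f_*[z]=0$. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
We may assume $j\ge1$. If $H^2_A=0$, Proposition \ref{prop:red} applies directly. Otherwise choose the sites by Lemma \ref{lem:gen}, and then $\mathcal K$ and $\epsilon$ by Proposition \ref{prop:zero}. For small $\lambda$, the map $\Psi_\lambda$ of Proposition \ref{prop:red} is within $\epsilon$ of $\Phi$ on $\mathcal K$. So it has a zero, which gives the required connection.
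\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Let $k_-\le k\le k_+$. Take a minimizing sequence in $\mathcal C_{\eta,k}$ and let $A_\infty\in\mathcal C_{\eta,l}$ be the limit given by Theorem \ref{thm:sed}. If $l<k$, then $l<k_+$, so $A_\infty$ is not ASD. Corollary \ref{cor:strict} and \eqref{eqn:lsc} give
\[
m_+(k)<\norm{F^+_{A_\infty}}_2^2\le m_+(k),
\]
which is impossible. Reversing the orientation excludes $l>k$. Hence $l=k$. By \eqref{eqn:lsc}, $A_\infty$ is a minimizer, and so no energy is lost.

If $k>k_+$, apply the construction of Section \ref{sec:test} to an ASD connection of charge $k_+$, with $j=k-k_+$. As $\lambda\to0$, the connections $A'$ bubble and $\norm{F^+_{A'}}_2\to0$. By \eqref{eqn:CW}, they form a minimizing sequence and the infimum is $8\pi^2k$. The case $k<k_-$ is symmetric.

(2) Apply Theorem \ref{thm:tech} to an ASD connection of charge $k_+$ with $\dim H^2_A=h_+$. For the other case, reverse the orientation.

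(3) This is Lemma \ref{lem:heat}, applied for both orientations.
\end{proof}

\section{Bundles without minimizers}\label{sec:gaps}

In this section $G=SO(3)$ and $M$ is simply connected. We use two known results.
\begin{itemize}
\item[(F1)] Every integral class of negative square is represented by a closed ASD form for some smooth metric. This is \cite[Theorem 1]{GK} with the orientation reversed.
\item[(F2)] For $k>0$, the ASD equation on $P_{\eta,k}$, with the conformal structure as an additional variable, has surjective linearization at every irreducible solution. The resulting moduli space projects to the conformal structures by a Fredholm map of index $8k-3(1+b^+)$. This is due to Freed and Uhlenbeck; see \cite{FU} and \cite[Section 4.3]{DK}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Let $g_0$ be a metric given by (F1) for the class $c$. The conformal structures near $g_0$ correspond to small sections of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$, whose graphs are the new bundles of ASD forms. Choose a separable Banach space of smooth sections that embeds continuously and densely in $C^\infty$, for instance the range of a heat operator. Let $\mathcal U$ be a small neighbourhood of $0$ in it. Since $d_A^+$ has finite dimensional cokernel, density shows that (F2) holds with parameter space $\mathcal U$.

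For $c'\in H^2(M,\Z)$, let $W_{c'}\subset\mathcal U$ be the set where the harmonic representative $\alpha'$ of $c'$ is ASD. It is defined by the $b^+$ equations $c'\cdot[\theta]=0$, where $\theta$ runs over a smoothly varying basis of the SD harmonic forms. At a point of $W_{c'}$, a variation $m:\Lambda^-\to\Lambda^+$ changes the ASD part of $\theta$ by $m^*\theta$ to first order. So the derivative of $c'\cdot[\theta]$ is $-\int\langle m\alpha',\theta\rangle$.

Let $\alpha$ be the harmonic representative of $c$. A linear relation among the derivatives of the equations for $W_c$ means that $\theta\otimes\alpha\equiv0$ for an SD harmonic form $\theta$. Unique continuation forces $\theta=0$. Thus $W=W_c$ is a nonempty submanifold of codimension $b^+$. After shrinking $\mathcal U$, there is a smooth retraction $\operatorname{pr}:\mathcal U\to W$ which is Fredholm of index $b^+$.

Let $c'$ be linearly independent of $c$. At a point of $W\cap W_{c'}$, a relation among the derivatives of all $2b^+$ equations means that $\theta\otimes\alpha+\theta'\otimes\alpha'\equiv0$. By the proof of Lemma \ref{lem:ucp}, $\alpha$ and $\alpha'$ are pointwise independent on a dense set, so $\theta=\theta'=0$. Hence $W\cap W_{c'}$ has codimension $b^+>0$ in $W$.

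Now let $k\in K_\eta$ with $0<4k\le b^++1$. The projection in (F2), followed by $\operatorname{pr}$, is a Fredholm map to $W$ of index
\[
8k-3(1+b^+)+b^+\le-1 .
\]
By the Sard-Smale theorem its image is meagre in $W$. By Baire's theorem, we can choose $g\in W$ outside these images and outside all the sets $W_{c'}$ with $c'$ independent of $c$.

For this metric, every ASD connection on $P_{\eta,k}$ with $4k\le b^++1$ is reducible. This includes $k=0$, where the connection is flat. As $M$ is simply connected, the holonomy lies in $SO(2)$. So the associated vector bundle is $\R\oplus L$, where $c_1(L)$ has an ASD harmonic representative. By the choice of $g$ and the primitivity of $c$, we have $c_1(L)=nc$. Since $w_2=\eta\ne0$, the integer $n$ is odd, and $4k=-p_1=-n^2c^2$. Conversely, each odd multiple of $c$ gives an ASD connection of this kind.

In particular $k_+\le-c^2/4$. By Theorem \ref{thm:main}(1), a minimizer of charge $k\ge-c^2/4$ must be ASD. The theorem follows.
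\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
Write $P=P_{\eta,k}$. Reversing the orientation if necessary, assume $k\ge0$. If $k<1$, then $k\le k_+$. The same holds if $k=1$ and $\eta\ne0$, because no flat connection has class $\eta$. In these cases Theorem \ref{thm:main}(1) gives a minimizer for every metric. If $\eta=0$ and $k\ge1$, then $P$ lifts to $SU(2)$ and $8k<3b^++3$. So $k$ is a gap for a generic metric, as in Remark \ref{rem:sharp}.

It remains to treat $k>1$ and $\eta\notin\{0,w_2(M)\}$. Let $c_0$ be a primitive lift of $\eta$. It is not characteristic, and $c_0^2\equiv-4k$ mod $4$. Since $b^\pm\ge2$, a theorem of Wall \cite{Wall} says that the automorphisms of the intersection form act transitively on the primitive non-characteristic vectors of a given square.

The form splits off a hyperbolic plane with isotropic basis $e,f$, where $e\cdot f=1$. If the form is odd, the complement can be taken to contain a vector $u$ of square $1$. Some vector $e+af$ or $e+af+u$, with $a\in\Z$, has square $c_0^2$, and it is primitive and not characteristic. After applying an automorphism, we may therefore assume $f\cdot c_0=1$.

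For $t\in\Z$, the class $c=c_0+2tf$ is a primitive lift of $\eta$ with $c^2=c_0^2+4t$. Choose $t$ so that $c^2=4-4k<0$. The equation $4k=-n^2c^2$ would give $(n^2-1)\abs{c^2}=4$, which is impossible for odd $n$. By Theorem \ref{thm:gaps}, $k$ is a gap for some metric.
\end{proof}

\end{document}
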